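\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\hk}{\mathsf{p}}

\begin{document}

\title[A splitting theorem for holomorphic sectional curvature]
{A splitting theorem for complete K\"ahler manifolds\\
with bounded semi-positive\\ holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

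\subjclass[2020]{Primary 53C55, Secondary 32Q10, 53C24.}
\keywords{Holomorphic sectional curvature, Splitting theorems, Busemann functions,
Heat kernels, Rational connectedness.}

\begin{abstract}
We prove a theorem of Cheeger--Gromoll type for holomorphic sectional curvature.
If a complete K\"ahler manifold with bounded semi-positive holomorphic sectional
curvature contains a line, then the line splits off isometrically, and the universal
cover has a flat factor $\C$.
As an application, we extend the structure theorem for compact K\"ahler manifolds
with semi-positive holomorphic sectional curvature to complete manifolds of bounded curvature.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec-1}

Yau conjectured in \cite{Yau82} that positivity of the holomorphic sectional curvature
forces a compact K\"ahler manifold to be rationally connected.
This was proved by Heier--Wong \cite{HW20} for projective manifolds and by Yang \cite{Yan18} in general.
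In \cite{Mat20}, Matsumura proposed that the semi-positive case should be
governed by a structure theorem, like those known for bisectional curvature and Ricci curvature.
He established it for projective manifolds in \cite{Mat22}.
Zhang--Zhang \cite{ZZ23} then showed that a simply connected compact K\"ahler manifold with
semi-positive holomorphic sectional curvature is projective and rationally connected,
and Matsumura \cite{Mat25} completed the compact K\"ahler case:
the universal cover is a product $\C^k\times F$ with $F$ rationally connected.

These proofs use MRC fibrations, Albanese maps, and holomorphic forms, and they depend on compactness.
For Ricci curvature, the corresponding decomposition follows from a statement about
complete manifolds, namely the splitting theorem of Cheeger--Gromoll \cite{CG71}.
The analogy was pointed out in \cite{ZZ23}, and a more differential-geometric
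approach to the structure theorem was asked for in \cite{Mat25}.
This leads to the following conjecture.
Recall that a \emph{line} is a geodesic $\gamma:\R\to X$ with $d(\gamma(t),\gamma(t'))=|t-t'|$ for all $t,t'$.

\begin{conj}\label{conj}
A complete K\"ahler manifold with semi-positive holomorphic sectional curvature
that contains a line is isometric to a product $\R\times N$.
\end{conj}

The closest earlier result that we know is due to Chu--Lee--Zhu \cite[Theorem 4.1]{CLZ24}.
They proved the splitting theorem when the mixed curvature $a\Ric+bH$ is semi-positive,
for constants with $a>0$ and $a+b>0$. Here $H$ is the holomorphic sectional curvature.
The excluded case $a=0$ is of a different nature.
The condition $H\geq0$ does not imply $\Ric\geq0$ (see \cite{Hit75}, \cite{Zha26}).
It controls the Hessian of a distance function $r$ only in the direction $J\nabla r$.
This is enough for Liu's three circle theorem \cite{Liu16},
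but the resulting operator is so degenerate that the maximum principle
propagates information only along one complex direction.

Our main result proves Conjecture \ref{conj} for manifolds of bounded curvature.

\begin{theo}\label{main-thm}
Let $(X,g)$ be a complete K\"ahler manifold whose holomorphic sectional curvature
satisfies $0\leq H_g\leq\Lambda$ for some constant $\Lambda$.
If $X$ contains a line $\gamma$, then the Busemann function of $\gamma$ is smooth and has parallel gradient.
In particular, $X$ is isometric to $\R\times N$ with $\gamma=\R\times\{\mathrm{pt}\}$,
and the universal cover of $X$ is biholomorphically isometric to $\C\times X'$
for a complete K\"ahler manifold $X'$.
\end{theo}

When $H_g\geq0$, an upper bound for $H_g$ is equivalent to an upper bound for the scalar curvature,
which is a multiple of the average of $H_g$.
The bound is automatic for covers of compact manifolds.
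We assume nothing about the injectivity radius, the volume growth, or the topology at infinity.
The upper bound is used essentially in the proof, and we do not know whether it can be removed.
Thus Conjecture \ref{conj} is not proved here for unbounded curvature.

Theorem \ref{main-thm} gives a structure theorem for complete manifolds.

\begin{cor}\label{main-cor}
Let $(X,g)$ be a complete K\"ahler manifold with bounded semi-positive holomorphic sectional curvature.
Then its universal cover is biholomorphically isometric to $\C^k\times F$,
where $F$ contains no line. Moreover the following hold.
\begin{itemize}
\item[$\bullet$] If $H_g$ is positive at one point, then no covering space of $X$ contains a line.
\item[$\bullet$] If the isometry group of $X$ acts cocompactly, then $F$ is a rationally connected projective manifold.
\end{itemize}
\end{cor}

For compact $X$, this recovers the theorem of \cite{Mat25} from the simply connected case
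(see Remark \ref{rem-compact}).

We briefly describe the proof. Let $b_\pm$ be the two Busemann functions of the line,
and put $f=-(b_++b_-)\geq0$. As in \cite{CG71}, the goal is to show that $f=0$.
Our substitute for the Laplacian comparison theorem is an inequality $\Delta f\leq Ch^{1/3}$,
where $h\geq 0$ is the sum of the second derivatives of $b_\pm$ in the directions $J\nabla b_\pm$.
The function $f$ is non-negative and almost concave along the volume-preserving vector field
$J\nabla(b_+-b_-)$, and $h$ measures its concavity.
Hence $h$ should be small on average near an orbit on which $f$ vanishes.
We make this precise with heat kernel averages at all small scales $\lambda^{-1}$ simultaneously.
The resulting estimate improves itself by the factor $\lambda^{-2/3}$, which forces $f=0$.

Some of the tools have well-known origins.
The second variation in the direction $J\gamma'$ goes back to Tsukamoto \cite{Tsu57},
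and Lemma \ref{lem-curv} is an averaging argument in the spirit of \cite{Roy80} and \cite{Yan18}.
Step \ref{step1} uses Bony's propagation of maxima \cite{Bon69}.
Step \ref{step4} is modeled on the commutator estimates of
DiPerna--Lions \cite{DL89} and Ambrosio--Trevisan \cite{AT14}.

Section \ref{Sec-2} contains the comparison inequality and the weights.
Theorem \ref{main-thm} and Corollary \ref{main-cor} are proved in Section \ref{Sec-3}.

All manifolds are connected. We work with real tangent vectors and write
$H_g(x)=R(x,Jx,Jx,x)/|x|^4$, where $J$ is the complex structure.
Integrals over $X$ are taken with respect to the volume measure unless another measure is shown.
The letter $C$ denotes positive constants that depend only on $n=\dim_\C X$.

\section{Preliminaries}\label{Sec-2}

Throughout this section, $(X,g)$ is a complete K\"ahler manifold with $0\leq H_g\leq1$.
By polarization, its curvature tensor satisfies $|R|\leq C$.

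\subsection{Curvature and Busemann functions}

For a function $A$ on a tangent space $T_zX$ and vectors $v,x\in T_zX$, we put
$$
Q_{v,x}(A):=A(Jv+Jx)+\tfrac72A(Jx)+\tfrac32A(x).
$$
If $A$ is a symmetric bilinear form, we write $A(y):=A(y,y)$. In this case
\begin{equation}\label{eq-Q}
Q_{v,x}(A)=A(Jv)+2A(Jv,Jx)+\tfrac92A(Jx)+\tfrac32A(x).
\end{equation}

\begin{lemm}\label{lem-curv}
Put $K_v(x,y):=R(x,v,v,y)$. Then $Q_{v,x}(K_v)\geq-|x|^4$ for all $v,x\in T_zX$.
\end{lemm}

\begin{proof}
The polynomial $P(t):=R(v+tx,J(v+tx),J(v+tx),v+tx)$ is non-negative.
The K\"ahler symmetries give $R(x,Jv,\cdot,\cdot)=R(v,Jx,\cdot,\cdot)$ and
$R(v,Jv,Jx,x)=K_v(x)+K_v(Jx)$. Hence
$$
P(t)=K_v(Jv)+4tK_v(Jv,Jx)+t^2\big(6K_v(Jx)+2K_v(x)\big)+c_3t^3+c_4t^4
$$
with $c_4\leq|x|^4$. The cubic term cancels in the following average:
$$
0\leq\tfrac89P(\tfrac34)+\tfrac19P(-\tfrac32)=Q_{v,x}(K_v)+\tfrac{27}{32}c_4.\qedhere
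$$
\end{proof}

Let $b(z):=\lim_{t\to\infty}(t-d(z,\gamma(t)))$ be the Busemann function of a ray $\gamma$.
It is $1$-Lipschitz. From every point $z$ there is a ray $\sigma$ with $b(\sigma(t))=b(z)+t$.
We call $\sigma'(0)$ an \emph{asymptotic vector} of $b$ at $z$. It equals $\nabla b(z)$ if $b$ is differentiable at $z$.
For every $T>0$ we have
\begin{equation}\label{eq-support}
b\geq b(z)+T-d(\cdot,\sigma(T)),
\end{equation}
with equality at $z$. Define
$$
D^2_zb(y):=\liminf_{t\to0}\frac{b(\exp_zty)+b(\exp_z(-ty))-2b(z)}{t^2}.
$$

\begin{lemm}\label{lem-comp}
Let $v$ be an asymptotic vector of $b$ at $z$.
\begin{itemize}
\item[(1)] We have $b(\exp_zy)\geq b(z)+\langle v,y\rangle-C|y|^2$ for $|y|\leq1$.
In particular, $b$ is semi-convex and $D^2_zb(y)\geq-C|y|^2$.
\item[(2)] We have $Q_{v,x}(D^2_zb)\geq-11|x|^3$ for all $x\in T_zX$.
\end{itemize}
\end{lemm}

\begin{proof}
Assertion (1) follows from \eqref{eq-support} with $T=2$ and the Hessian comparison theorem.

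Let $V$ be a piecewise smooth vector field along $\sigma|_{[0,T]}$ with $V(T)=0$.
By \eqref{eq-support} and the second variation of energy for $\exp_{\sigma(r)}(tV(r))$, we have
$$
D^2_zb(V(0))\geq-\int_0^T\big(|V'|^2-K_{\sigma'}(V)\big)\,dr.
$$
Put $a(r):=1-r/T$. If $x=0$, take $V=aJ\sigma'$ and let $T\to\infty$.
Otherwise, extend $x$ by parallel transport, take $T\geq2/|x|$, and put $\eta(r):=\max\{1-|x|r,0\}$.
We use the three fields
$$
V_1=J(a\sigma'+\eta x),\qquad V_2=\eta Jx,\qquad V_3=\eta x
$$
with the weights $1$, $\frac72$, $\frac32$.
The weighted sum of the integrals $\int|V_i'|^2$ is at most $2/T+7|x|^3$.
The weighted sum of the terms $K_{\sigma'}(V_i)$ equals $a^2Q_{\sigma',\eta x/a}(K_{\sigma'})$.
By Lemma \ref{lem-curv}, it is at least $-4|x|^4$ on $[0,1/|x|]$ and is non-negative elsewhere.
Thus $Q_{v,x}(D_z^2b)\geq-2/T-11|x|^3$, and we let $T\to\infty$.
\end{proof}

We will use this inequality through the following algebraic consequences.

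\begin{lemm}\label{lem-alg}
Let $A\geq-Cg$ be a symmetric bilinear form on $T_zX$, let $|v|\leq2$, and let $\epsilon\geq0$.
Assume that $Q_{v,x}(A)\geq-11|x|^3-\epsilon$ whenever $|x|\leq1$.
Then $A(Jv)+\epsilon\geq0$.
Moreover, let $h\geq A(Jv)+\epsilon$ and $m:=\min\{1,h^{1/3}\}$.
Then the following hold for every unit vector $y$.
\begin{itemize}
\item[(1)] $\tr A\geq-Cm$, \ $\tr A+2A(y)\geq-Cm$, \ and \ $|A|\leq C(\tr A+Cm)$.
\item[(2)] $|A(Jv,y)|\leq C(h/r+r|A|+r^2)$ for every $r>0$.
\end{itemize}
\end{lemm}

\begin{proof}
The first assertion is the case $x=0$.
Averaging \eqref{eq-Q} over $x=\pm rJy$ with $0<r\leq1$, we obtain
\begin{equation}\label{eq-three}
3A(y)+A(Jy)\geq-\tfrac23(h/r^2+11r).
\end{equation}
The left-hand side is therefore at least $-Cm$.
Indeed, we take $r=m$ if $0<h\leq1$, let $r\to0$ if $h=0$, and use $A\geq-Cg$ if $h>1$.
Exchanging $y$ and $Jy$ and adding gives $A(y)+A(Jy)\geq-Cm$.
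Summation over a unitary basis containing $y$ proves the first two inequalities in (1).
The second one bounds all eigenvalues of $A$ from below by $-\frac12(\tr A+Cm)$, which implies the third.

For $r\leq1$, formula \eqref{eq-Q} with $x=\pm rJy$ gives $2r|A(Jv,y)|\leq h+6r^2|A|+11r^3$.
For $r\geq1$, assertion (2) is trivial.
\end{proof}

\subsection{Heat semigroups and weight functions}

Let $P_t=e^{t\Delta}$ be the heat semigroup and $\hk_t(z,z')$ its kernel.
We recall standard consequences of completeness and $\Ric\geq-C$.
We have $P_t1=1$, and the Laplacian comparison theorem gives
$P_t(1+d_o^2)\leq e^{Ct}(1+d_o^2)$ for the distance $d_o$ from a point.
By the two-sided Gaussian bounds, the gradient bound, and the Harnack inequality
(see \cite{LY86}, \cite{Dav89}), there is $\beta=\beta(n)\geq2$ such that, for $0<t\leq t'\leq1$,
\begin{gather}
\hk_t(z,z')+\sqrt t\,|\nabla_z\hk_t(z,z')|\leq Ce^{-d(z,z')^2/(Ct)}\,\hk_{\beta t}(z,z'),\label{eq-gauss}\\
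\hk_t(z,z')\leq C(t'/t)^{2n}\,\hk_{t'}(z,z').\label{eq-harnack}
\end{gather}
For a Lipschitz function $\Phi$, the Bakry--\'Emery inequalities (see \cite{BGL14}) give
$|\nabla P_t\Phi|^2\leq e^{Ct}P_t|\nabla\Phi|^2$ for all $t>0$, and
\begin{equation}\label{eq-var}
P_t(\Phi^2)\leq(P_t\Phi)^2+Ct\,P_t|\nabla\Phi|^2\qquad(0<t\leq1).
\end{equation}

From now on $\lambda\geq\lambda_0$, where $\lambda_0$ is a large constant depending only on $n$.
We will enlarge $\lambda_0$ finitely many times. The constants $C$ do not depend on this choice.
Put
$$
s:=\lambda^{-2},\qquad \nu_\lambda(r):=\lambda^2e^{-\lambda^2(r-s)},\qquad
\Pi_\lambda:=\int_s^\infty\nu_\lambda(r)P_r\,dr.
$$
Note that $\nu_\lambda$ is a probability density on $[s,\infty)$.
Let $\omega$ be a non-zero finite positive measure with compact support.
Then $\theta:=\Pi_\lambda\omega$ is a smooth positive function of total mass $\omega(X)$,
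and $(1+d_o^2)\theta$ is integrable. We write $\|\Phi\|_\theta^2:=\int|\Phi|^2\theta$.

\begin{lemm}\label{lem-weight}
The weight $\theta=\Pi_\lambda\omega$ has the following properties.
\begin{itemize}
\item[(1)] $P_t\theta\leq e^{\lambda^2t}\theta$ and $\|P_t\Phi\|_\theta\leq e^{\lambda^2t/2}\|\Phi\|_\theta$ for $t\geq0$.
\item[(2)] $P_r\omega\leq Ce^{\lambda^2r}\theta$ for $r\geq s/2$.
\item[(3)] $|\nabla P_r\omega|\leq C\lambda P_{r+(\beta-1)s/2}\,\omega$ for $r\geq s/2$. Consequently,
$$
\int_{s/2}^\infty\lambda^2e^{-\lambda^2r}|\nabla P_r\omega|\,dr\leq C\lambda\theta
\quad\text{and}\quad|\nabla\theta|\leq C\lambda\theta.
$$
\item[(4)] $\Delta\theta=\lambda^2(\theta-P_s\omega)$.
\end{itemize}
Assertion $(3)$ also holds for a signed measure $\omega$, with $|\omega|$ used on the right-hand sides.
\end{lemm}

\begin{proof}
The first part of (1) follows by shifting the variable $r$.
The second part then follows from $(P_t\Phi)^2\leq P_t(\Phi^2)$.
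By \eqref{eq-harnack}, we have $P_{s/2}\omega\leq CP_r\omega$ for $r\in[s,2s]$.
Hence $P_{s/2}\omega\leq C\theta$, and (1) gives (2).
For (3), write $P_r=P_{s/2}P_{r-s/2}$, apply \eqref{eq-gauss}, and shift the variable again.
Assertion (4) follows from integration by parts in $r$.
\end{proof}

\section{Proof of Theorem \ref{main-thm} and its corollary}\label{Sec-3}

\begin{proof}[Proof of Theorem \ref{main-thm}]
After rescaling, we may assume that $0\leq H_g\leq1$.
Let $b_\pm$ be the Busemann functions of the rays $t\mapsto\gamma(\pm t)$, and put
$$
f:=-(b_++b_-),\qquad u:=\tfrac12(b_+-b_-),\qquad\xi:=J\nabla u,\qquad Z:=\{f=0\}.
$$
The triangle inequality gives $f\geq0$, and $Z$ contains $\gamma$.
The vector field $\xi$ is bounded. It is Hamiltonian, so $\Div\xi=0$ in the sense of distributions.
We write $\xi\Phi:=\langle\xi,\nabla\Phi\rangle$.

The proof has five steps.
Step \ref{step1} constructs an orbit of $\xi$ in $Z$, and Step \ref{step2} proves the main weighted inequality.
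Steps \ref{step3} and \ref{step4} estimate the two terms on its right-hand side for weights centered on this orbit.
Step \ref{step5} concludes the proof.

\begin{step}[An orbit contained in $Z$]\label{step1}
\

\begin{claim}\label{claim-1}
The functions $b_\pm$ are differentiable at every point of $Z$, and $\xi$ is continuous at these points.
There is a unit speed $C^1$-curve $c:\R\to Z$ with $c'=\xi(c)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-1}]
Let $z_0\in Z$, and let $v_\pm$ be asymptotic vectors of $b_\pm$ at $z_0$.
Since $b_++b_-\leq0$ with equality at $z_0$, Lemma \ref{lem-comp} (1) gives $v_-=-v_+$ and
$$
|b_\pm(\exp_{z_0}y)-b_\pm(z_0)-\langle v_\pm,y\rangle|\leq C|y|^2\qquad(|y|\leq1).
$$
In a chart, compare this estimate with Lemma \ref{lem-comp} (1) at a nearby point $z$,
using increments of length $|z-z_0|$.
It follows that every asymptotic vector of $b_\pm$ at $z$ is within $O(|z-z_0|)$ of $v_\pm$,
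locally uniformly in $z_0$.
Thus $\xi$ is continuous at $z_0$, and $\xi|_Z$ is a locally Lipschitz unit vector field.
Extend $\xi|_Z$ to a locally Lipschitz vector field on $X$.

We use the following theorem of Bony \cite[Th\'eor\`eme 2.1]{Bon69}.
Suppose that, for every open coordinate ball $B$ disjoint from a closed set $Z$,
a locally Lipschitz vector field is tangent to $\partial B$ at the points of $\partial B\cap Z$.
Then every integral curve that meets $Z$ stays in $Z$.
Since $X$ is complete and $|\xi|=1$ on $Z$, it remains to check this tangency.

Suppose that $\xi(z_0)$ is transverse to $\partial B$ at $z_0\in\partial B\cap Z$.
Shrinking $B$, we may assume that $\overline B\cap Z=\{z_0\}$.
Let $z_1$ and $r_1$ be the center and the radius of $B$, and put $\psi:=e^{-N|z-z_1|^2}-e^{-Nr_1^2}$.
For large $N$, we have $\Hess\psi(\xi(z_0))>0$.
Choose a compact neighborhood $U$ of $z_0$ and $c_0>0$ such that
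$\Hess\psi(Jv)\geq c_0$ for every asymptotic vector $v$ of $b_-$ at a point of $U$.

For small $t>0$, the function $f-t\psi$ is positive on $\partial U$ and vanishes at $z_0$.
It therefore attains its minimum over $U$ at an interior point $z$.
Let $v_\pm$ now be asymptotic vectors at $z$. Then
$$
v_++v_-=-t\nabla\psi(z),\qquad D_z^2b_+(y)+D_z^2b_-(y)\leq-t\Hess\psi(y)\quad(y\in T_zX).
$$
Together with Lemma \ref{lem-comp} (1), this shows that $D^2_zb_+(y)\leq C'|y|^2$, with $C'$ independent of $t$.
Lemma \ref{lem-comp} (2) for $b_+$ and $x=t\nabla\psi(z)$ then gives $D^2_zb_+(Jv_-)\geq-O(t^2)$.
The same lemma for $b_-$ and $x=0$ gives $D^2_zb_-(Jv_-)\geq0$.
Hence $c_0t\leq O(t^2)$, which is impossible for small $t$.
\end{proof}
\end{step}

\begin{step}[The main weighted inequality]\label{step2}
\

\begin{claim}\label{claim-2}
There are a measurable function $m:X\to[0,1]$ and a constant $C_1=C_1(n)$ such that
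$$
\mu:=C_1m-\Delta f
$$
is a positive Radon measure with $|\Hess u|\leq C\mu$.
Moreover, for every $\lambda\geq\lambda_0$ and every weight $\theta=\Pi_\lambda\omega$, we have
\begin{align}
\lambda\|\nabla f\|_\theta&\leq C\big(\|m\|_\theta+\lambda^2\|f\|_\theta\big),\label{eq-grad}\\
\|m\|_\theta&\leq C\lambda^{-2/3}\big(\lambda^2\|f\|_\theta+\|\xi\theta/\theta\|_\theta\big).\label{eq-main}
\end{align}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-2}]
We first regularize $b_\pm$.
By semi-convexity, $\Hess b_\pm$ is a measure with non-negative singular part.
By Alexandrov's theorem \cite[Section 6.4]{EG15}, the density $A_\pm$ of its absolutely continuous part
is the second derivative of $b_\pm$ almost everywhere.
Hence Lemma \ref{lem-comp} gives, almost everywhere and for all $x$,
\begin{equation}\label{eq-ae}
A_\pm\geq-Cg,\qquad Q_{\nabla b_\pm,x}(A_\pm)\geq-11|x|^3.
\end{equation}

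Let $b_{\pm,j}(z)$ be the average of $b_\pm(\exp_zy)$ against a radial mollifier supported in $|y|\leq1/j$
(the Riemannian convolution of \cite{GW73}).
Suppose that $z$ moves along a unit speed geodesic and that $y$ is parallel along it.
Then the curve $\exp_zy$ has acceleration $O(1/j)$, and its velocity is within $O(1/j)$
of the parallel translate of the velocity of $z$, locally uniformly.
Thus $\Hess b_{\pm,j}$ is a mollification of the measure $\Hess b_\pm$, up to an error $O(1/j)$.
Discarding the singular part, we obtain forms $A_{\pm,j}\to A_\pm$ in $L^1_{\rm loc}$ such that
$$
\Hess b_{\pm,j}\geq A_{\pm,j}\geq-Cg,\qquad|\nabla b_{\pm,j}|\leq2
$$
on each compact set for large $j$.
Further $b_{\pm,j}\to b_\pm$ locally uniformly, and $\nabla b_{\pm,j}\to\nabla b_\pm$ almost everywhere along a subsequence.
The expression $Q_{v,x}(A)$ is monotone in $A$. Therefore \eqref{eq-ae} implies
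$$
Q_{\nabla b_{\pm,j},x}(\Hess b_{\pm,j})\geq-11|x|^3-\epsilon_j\qquad(|x|\leq1)
$$
almost everywhere, where
$$
\epsilon_j:=C\sum_\pm\big(|A_{\pm,j}-A_\pm|+|A_\pm||\nabla b_{\pm,j}-\nabla b_\pm|\big)\longrightarrow0
\quad\text{in }L^1_{\rm loc}.
$$

Define $f_j\geq0$, $u_j$, and $\xi_j$ from $b_{\pm,j}$ by the same formulas as before, and put
$$
h_j:=\sum_\pm\big(\Hess b_{\pm,j}(J\nabla b_{\pm,j})+\epsilon_j\big),\quad
m_j:=\min\{1,h_j^{1/3}\},\quad\mu_j:=C_1m_j-\Delta f_j.
$$
Both summands of $h_j$ are non-negative. If $C_1$ is large, Lemma \ref{lem-alg} (1) gives
\begin{equation}\label{eq-mu}
|\Hess b_{\pm,j}|\leq C\mu_j,\qquad\Hess f_j\leq\tfrac12\mu_j\,g.
\end{equation}
Pass to a subsequence along which $m_j$ and $m_j^2$ converge weakly-$*$,
and define $m\geq0$ so that $m^2$ is the limit of $m_j^2$.
The limit of $m_j$ is at most $m$. Thus \eqref{eq-mu} proves the first assertion of the claim.

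Until we let $j\to\infty$, we work with the approximations and omit the index $j$.
Fix $\e>0$, and put
$$
\bar f:=f+\e,\qquad\tau:=|\nabla f|,\qquad w:=(\tau^2+\lambda^2\bar f^2)^{1/2}.
$$
Let $0\leq\zeta\leq1$ be a smooth function with compact support and $|\nabla\zeta|\leq1$. Put
$$
\vartheta:=\zeta^4\theta,\qquad\Gamma:=\lambda+|\nabla\vartheta|/\vartheta,\qquad
Y:=\int\vartheta\,(m^2+\Gamma^4\bar f^2).
$$
Expressions involving $1/\vartheta$ are integrated over $\{\vartheta>0\}$.
Lemma \ref{lem-weight} (3) gives $\vartheta\Gamma^4\leq C\lambda^4\theta$.
We now integrate three divergence inequalities against $\vartheta$.

\smallskip
\emph{First inequality.} By \eqref{eq-mu}, we have
$$
\Div\Big(\frac{\tau^2\nabla f}{\bar f}\Big)
=\frac{\tau^2\Delta f+2\Hess f(\nabla f)}{\bar f}-\frac{\tau^4}{\bar f^2}
\leq\frac{C_1m\tau^2}{\bar f}-\frac{\tau^4}{\bar f^2}.
$$
Hence $\int\vartheta\tau^4/\bar f^2\leq\int\vartheta(C_1m\tau^2+\Gamma\tau^3)/\bar f$,
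and Young's inequality gives $\int\vartheta\tau^4/\bar f^2\leq CY$.
Since $\Gamma^2\tau^2\leq\tau^4/\bar f^2+\Gamma^4\bar f^2$, we obtain
\begin{equation}\label{eq-first}
\int\vartheta\,\Gamma^2w^2\leq CY.
\end{equation}

\emph{Second inequality.} Again by \eqref{eq-mu},
$$
\Div(w\nabla f)=w\Delta f+\frac{\Hess f(\nabla f)+\lambda^2\bar f\tau^2}{w}
\leq-\tfrac12w\mu+C_1wm+\lambda w^2.
$$
Using \eqref{eq-first} and $wm\leq(m^2+\lambda^2w^2)/\lambda$, we obtain
\begin{equation}\label{eq-second}
\int\vartheta\,(w\mu+\lambda w^2)\leq C\int\vartheta\,(wm+\Gamma w^2)\leq CY/\lambda.
\end{equation}

\emph{Third inequality.} Here we use the concavity of $f$ along $\xi$. Put $q:=\xi f$.
Note that $J\nabla b_\pm=\pm\xi-\frac12J\nabla f$.
Let $N\geq1$ be a constant to be chosen.
Lemma \ref{lem-alg} (2) with $r=Nw$, together with \eqref{eq-mu}, shows that every unit vector $y$ satisfies
$$
w\,|\Hess b_\pm(\xi,y)|\leq C\mathcal E,\qquad\text{where }\ \mathcal E:=h/N+N^2(w^2\mu+w^3).
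$$
Since $J$ is parallel, we have
$$
\xi q=\Hess f(\xi)-\Hess u(\xi,J\nabla f),\qquad\xi(\tau^2)=2\Hess f(\xi,\nabla f).
$$
We also have
$$
h-2\epsilon=-\Hess f(\xi)-2\Hess u(\xi,J\nabla f)-\tfrac14\Hess f(J\nabla f).
$$
It follows that
\begin{equation}\label{eq-xi}
|\xi q+h|\leq2\epsilon+C\mathcal E,\qquad|\xi(\tau^2)|\leq C\mathcal E.
\end{equation}

Define smooth functions
$$
\rho:=(q^2+w^4)^{1/4},\qquad\Psi:=-\frac q\rho+\frac{\lambda\bar fq}{4\rho^2}.
$$
We have $\lambda\e\leq\lambda\bar f\leq w\leq\rho$ and $|q|\leq\rho^2$, and hence $|\Psi|\leq\rho$.
Differentiation gives
$$
\xi\Psi=\frac{\lambda q^2}{4\rho^2}-\alpha_1\,\xi q+\alpha_2\,\xi(w^2),
$$
where
$$
\alpha_1=\frac1\rho-\frac{q^2}{2\rho^5}-\frac{\lambda\bar fw^4}{4\rho^6},\qquad
\alpha_2=\frac{qw^2}{\rho^5}\Big(\frac12-\frac{\lambda\bar f}{4\rho}\Big).
$$
Thus $1/(4\rho)\leq\alpha_1\leq1/\rho$ and $|\alpha_2|\leq w^2/\rho^3\leq1/\rho$.
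Further,
$$
\xi(w^2)=\xi(\tau^2)+2\lambda^2\bar fq,\qquad
|\alpha_2\lambda^2\bar fq|\leq\lambda w^2,\qquad q^2/\rho^2\geq\rho^2-w^2.
$$
Insert \eqref{eq-xi} and choose $N=N(n)$ large. We find
$$
\xi\Psi\geq\frac h{8\rho}+\frac{\lambda\rho^2}4-C(w\mu+\lambda w^2)-\frac{2\epsilon}{\lambda\e}.
$$
Since $\Div\xi=0$, we have
$$
\int\vartheta\,\xi\Psi=-\int\Psi\,\xi\vartheta
\leq\frac\lambda8\int\vartheta\rho^2+\frac2\lambda\int\frac{(\xi\vartheta)^2}\vartheta.
$$
Combining these two inequalities with \eqref{eq-second} gives
$$
\int\vartheta\Big(\frac h\rho+\lambda\rho^2\Big)
\leq\frac C\lambda\Big(Y+\int\frac{(\xi\vartheta)^2}\vartheta+\frac1\e\int\vartheta\epsilon\Big).
$$
On the other hand,
$\lambda^{1/3}m^2\leq(h/\rho)^{2/3}(\lambda\rho^2)^{1/3}\leq h/\rho+\lambda\rho^2$. Therefore
\begin{equation}\label{eq-third}
\lambda^{4/3}\int\vartheta m^2\leq C\Big(Y+\int\frac{(\xi\vartheta)^2}\vartheta+\frac1\e\int\vartheta\epsilon\Big).
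\end{equation}

In \eqref{eq-first} and \eqref{eq-third}, first let $j\to\infty$, then let $\e\to0$,
and finally let $\zeta$ increase to $1$ with $\sup|\nabla\zeta|\to0$.
We obtain \eqref{eq-grad} and
$$
\lambda^{4/3}\|m\|_\theta^2\leq C\big(\|m\|_\theta^2+\lambda^4\|f\|_\theta^2+\|\xi\theta/\theta\|_\theta^2\big).
$$
For large $\lambda_0$, this implies \eqref{eq-main}.
\end{proof}

We record a formula that follows from the definition of $\mu$ and a cut-off argument.
If $\Theta\geq0$ is locally Lipschitz and $\Theta$, $|\nabla\Theta|$ are integrable, then
\begin{equation}\label{eq-parts}
0\leq\int\Theta\,d\mu=\int\big(C_1m\Theta+\langle\nabla\Theta,\nabla f\rangle\big).
\end{equation}
\end{step}

\begin{step}[The estimate of $f$]\label{step3}
Fix a non-zero function $\chi\in C_c^\infty(\R)$, and let $\omega$ be the push-forward of
$\chi(t)^2dt$ by the curve $c$ of Claim \ref{claim-1}. Put
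$$
\theta_\lambda:=\Pi_\lambda\omega,\qquad\|\cdot\|_\lambda:=\|\cdot\|_{\theta_\lambda},\qquad
M:=\sup_{\lambda\geq\lambda_0}\|m\|_\lambda.
$$
The number $M$ is finite, since $m\leq1$ and every $\theta_\lambda$ has mass $\int\chi^2$.

\begin{claim}\label{claim-3}
For every $\lambda\geq\lambda_0$, we have $\lambda^2\|f\|_\lambda+\lambda\|\nabla f\|_\lambda\leq CM$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-3}]
By \eqref{eq-grad}, it suffices to estimate $\|f\|_\lambda$.
We have
$$
\partial_rP_rf(z)=-\int\langle\nabla\hk_r(z,\cdot),\nabla f\rangle.
$$
Hence \eqref{eq-parts} gives
\begin{equation}\label{eq-mean}
P_{t'}f\leq P_tf+C_1\int_t^{t'}P_rm\,dr\qquad(0\leq t\leq t'\leq1).
\end{equation}
For $0<\delta\leq1$, the same formula and \eqref{eq-gauss} give
$|f-P_{\delta s}f|\leq C\int_0^{\delta s}r^{-1/2}P_{\beta r}|\nabla f|\,dr$.
By Lemma \ref{lem-weight} (1) and \eqref{eq-grad},
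$$
\|f-P_{\delta s}f\|_\lambda\leq C\sqrt\delta\,\lambda^{-1}\|\nabla f\|_\lambda
\leq C\sqrt\delta\,\big(\|f\|_\lambda+sM\big).
$$
Fix $\delta=\delta(n)$ so that the last coefficient is at most $\frac12$.
Let $T\geq1$ be a constant to be chosen, assume that $\beta Ts\leq1$, and put $\tilde f:=P_{Ts}f$.
We write $C_T$ for constants depending only on $n$ and $T$.
By \eqref{eq-harnack}, we have $P_{\delta s}f\leq C_T\tilde f$. Therefore
\begin{equation}\label{eq-f1}
\|f\|_\lambda\leq C_T\|\tilde f\|_\lambda+sM.
\end{equation}

By \eqref{eq-gauss} and \eqref{eq-mean},
$$
|\nabla\tilde f|\leq C\lambda T^{-1/2}P_{\beta Ts}f
\leq C\lambda T^{-1/2}\Big(\tilde f+C_1\int_{Ts}^{\beta Ts}P_rm\,dr\Big).
$$
Lemma \ref{lem-weight} (1) then yields
\begin{equation}\label{eq-f2}
\lambda^{-1}\|\nabla\tilde f\|_\lambda\leq CT^{-1/2}\|\tilde f\|_\lambda+C_TsM.
\end{equation}
Next we use Lemma \ref{lem-weight} (4), (3), (2) and inequality \eqref{eq-var}:
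\begin{align*}
\|\tilde f\|_\lambda^2
&=\int P_s(\tilde f^2)\,d\omega-2s\int\tilde f\,\langle\nabla\theta_\lambda,\nabla\tilde f\rangle\\
&\leq\int(P_s\tilde f)^2d\omega+C\lambda^{-2}\|\nabla\tilde f\|^2_\lambda
+C\lambda^{-1}\|\tilde f\|_\lambda\|\nabla\tilde f\|_\lambda.
\end{align*}
The constants $C$ do not depend on $T$.
Thus, by \eqref{eq-f2}, we can fix $T=T(n)$ so large that
\begin{equation}\label{eq-f3}
\|\tilde f\|_\lambda\leq C\|P_s\tilde f\|_{L^2(\omega)}+CsM.
\end{equation}
We enlarge $\lambda_0$ so that the assumption $\beta Ts\leq1$ holds.

Finally, $f$ vanishes on the support of $\omega$.
On this support, \eqref{eq-mean} gives $P_s\tilde f\leq C_1\int_0^{(T+1)s}P_rm\,dr$.
For $0<r\leq(T+1)s$, Lemma \ref{lem-weight} (2) with the parameter $\max\{\lambda,r^{-1/2}\}$ shows that
$$
\|P_rm\|_{L^2(\omega)}^2\leq\int m^2P_r\omega\leq CM^2.
$$
Hence $\|P_s\tilde f\|_{L^2(\omega)}\leq CsM$.
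The claim follows from \eqref{eq-f1} and \eqref{eq-f3}.
\end{proof}
\end{step}

\begin{step}[The derivative of the weights along $\xi$]\label{step4}
The trivial bound for $|\xi\theta_\lambda/\theta_\lambda|$ is $C\lambda$.
We obtain a much better estimate because $\omega$ is almost invariant under $\xi$,
and the failure of $\xi$ to commute with $P_t$ is controlled by $\mu$.

\begin{claim}\label{claim-4}
For every $\lambda\geq\lambda_0$, we have
$\|\xi\theta_\lambda/\theta_\lambda\|_\lambda\leq2\|\chi'\|_{L^2(\R)}+CM$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-4}]
By duality, it suffices to bound $\int\Phi\,\xi\theta_\lambda$ for
$\Phi\in C_c^\infty(X)$ with $\|\Phi\|_\lambda=1$. Put $\omega_t:=P_t\omega$.

The Lie derivative $S:=\mathcal L_\xi g$ is a measure, and $|S|\leq C\mu$ by Claim \ref{claim-2}.
Since $\Div\xi=0$, smooth functions $\phi,\psi$ satisfy
$$
\Div\big((\xi\phi)\nabla\psi+(\xi\psi)\nabla\phi-\langle\nabla\phi,\nabla\psi\rangle\xi\big)
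=(\xi\phi)\Delta\psi+(\xi\psi)\Delta\phi+S(\nabla\phi,\nabla\psi).
$$
Fix $r>0$ and put $I(t):=\int\omega_t\,\xi(P_{r-t}\Phi)$ for $0<t\leq r$.
The functions $\omega_t$, $P_{r-t}\Phi$, their Laplacians, and the gradients of all these belong to $L^2$.
Thus we may integrate the above identity using cut-off functions, and we obtain
$$
|I'(t)|=\Big|\int\Delta\omega_t\,\xi(P_{r-t}\Phi)+(\xi\omega_t)\,\Delta P_{r-t}\Phi\Big|
\leq C\int|\nabla\omega_t||\nabla P_{r-t}\Phi|\,d\mu.
$$
We have $I(r)=-\int\Phi\,\xi\omega_r$. By Claim \ref{claim-1},
$$
\lim_{t\to0}I(t)=\int\xi(P_r\Phi)\,d\omega=-2\int_\R\chi\chi'\,(P_r\Phi)\circ c.
$$
Integrate over $r$ against $\nu_\lambda$.
By the Cauchy--Schwarz inequality, the contribution of the last expression is at most
$2\|\chi'\|_{L^2}\|\Phi\|_\lambda$. It remains to show that
$$
E:=\int_s^\infty\nu_\lambda(r)\int_0^r\Big(\int|\nabla\omega_t||\nabla P_{r-t}\Phi|\,d\mu\Big)dt\,dr\leq CM.
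$$
Put
$$
\Phi^*:=\Pi_\lambda|\Phi|,\qquad G:=\int_0^sr^{-1/2}P_{\beta r}|\Phi|\,dr.
$$

First consider the range $t\geq s/2$.
Write $\nu_\lambda(r)=e\,\lambda^2e^{-\lambda^2t}e^{-\lambda^2(r-t)}$.
Lemma \ref{lem-weight} (3) and \eqref{eq-gauss} give
$$
\int_{s/2}^\infty\lambda^2e^{-\lambda^2t}|\nabla\omega_t|\,dt\leq C\lambda\theta_\lambda,\qquad
\int_0^\infty e^{-\lambda^2r}|\nabla P_r\Phi|\,dr\leq C(G+\lambda^{-1}\Phi^*).
$$
Next consider the range $t\leq s/2$, and put $\kappa(t):=t^{-1/2}\geq\sqrt2\lambda$.
Then \eqref{eq-gauss} and Lemma \ref{lem-weight} (2), (3) give
$$
|\nabla\omega_t|\leq Ct^{-1/2}\theta_{\kappa(t)},\qquad
\int_s^\infty\nu_\lambda(r)|\nabla P_{r-t}\Phi|\,dr\leq C\lambda\Phi^*.
$$
Consequently,
\begin{equation}\label{eq-E}
E\leq C\lambda\int\theta_\lambda G\,d\mu+C\int\theta_\lambda\Phi^*d\mu
+C\lambda\int_0^{s/2}t^{-1/2}\Big(\int\theta_{\kappa(t)}\Phi^*d\mu\Big)dt.
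\end{equation}

Let $\kappa=\lambda$ or $\kappa\geq\sqrt2\lambda$.
We have $P_r\theta_\kappa\leq Ce^{\lambda^2r}\theta_\lambda$ for $r\geq s$.
For $\kappa=\lambda$, this is Lemma \ref{lem-weight} (1).
For $\kappa\geq\sqrt2\lambda$, it follows from Lemma \ref{lem-weight} (2), since
$\int_{\kappa^{-2}}^\infty\nu_\kappa(r')e^{\lambda^2r'}dr'\leq2e$. Hence
$$
\|\Phi^*\|_\kappa\leq C\int_s^\infty\nu_\lambda(r)e^{\lambda^2r/2}dr\leq C.
$$
Lemma \ref{lem-weight} (3) gives $|\nabla(\theta_\kappa\Phi^*)|\leq C\kappa\theta_\kappa\Phi^*$.
Thus \eqref{eq-parts} and Claim \ref{claim-3} imply
$$
\int\theta_\kappa\Phi^*d\mu\leq C\big(\|m\|_\kappa+\kappa\|\nabla f\|_\kappa\big)\|\Phi^*\|_\kappa\leq CM.
$$
The last two terms of \eqref{eq-E} are therefore at most $CM$.

For the first term, put $\varphi:=\theta_\lambda^{1/2}$.
Lemma \ref{lem-weight} (3) gives $\varphi(z)\leq e^{C\lambda d(z,z')}\varphi(z')$.
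For $r\leq s$, this exponential is absorbed by the Gaussian factor in \eqref{eq-gauss},
so that $\varphi P_{\beta r}|\Phi|\leq CP_{\beta^2r}(\varphi|\Phi|)$.
Thus $\varphi G\leq C\Xi$, where
$$
\Xi:=\int_0^\infty r^{-1/2}e^{-\lambda^2r}P_r(\varphi|\Phi|)\,dr
=\sqrt\pi\,(\lambda^2-\Delta)^{-1/2}(\varphi|\Phi|).
$$
The function $\Xi$ is non-negative and Lipschitz. The spectral theorem gives
$$
\lambda^2\|\Xi\|_{L^2}^2+\|\nabla\Xi\|_{L^2}^2=\pi\|\Phi\|_\lambda^2=\pi.
$$
Applying \eqref{eq-parts} to $\varphi\Xi$ and using Claim \ref{claim-3}, we conclude that
$$
\lambda\int\theta_\lambda G\,d\mu
\leq C\lambda\int\varphi\,\big(m\,\Xi+|\nabla f|(\lambda\Xi+|\nabla\Xi|)\big)
\leq C\big(\|m\|_\lambda+\lambda\|\nabla f\|_\lambda\big)\leq CM.\qedhere
$$
\end{proof}
\end{step}

\begin{step}[The splitting]\label{step5}
Substitute Claims \ref{claim-3} and \ref{claim-4} into \eqref{eq-main},
and take the supremum over $\lambda\geq\lambda_0$. We obtain
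$$
M\leq C\lambda_0^{-2/3}\big(M+\|\chi'\|_{L^2}\big).
$$
Fix $\lambda_0$ so that $C\lambda_0^{-2/3}\leq\frac12$. This choice does not depend on $\chi$.
Since $M$ is finite, we get $M\leq\|\chi'\|_{L^2}$. Claim \ref{claim-3} now gives
$$
\int f^2\,\Pi_{\lambda_0}\omega\leq C\int_\R(\chi')^2.
$$
Take $\chi(t)=\chi_1(t/L)$, where $\chi_1=1$ on $[-1,1]$ and $L\geq1$.
The right-hand side is $O(1/L)$.
The weight on the left is at least $\Pi_{\lambda_0}\big(c_*(dt|_{[-1,1]})\big)$,
which is positive on all of $X$ and is independent of $L$.
Letting $L\to\infty$, we conclude that $f=0$ on $X$.

Thus $b_-=-b_+$ is both semi-convex and semi-concave.
It follows that $\Hess b_+=A_+=-A_-$ has no singular part.
Inequality \eqref{eq-ae} with $x=0$ shows that $A_\pm(J\nabla b_\pm)=0$ almost everywhere.
Apply \eqref{eq-three} with $h=0$ to both $A_+$ and $A_-$, and let $r\to0$.
This gives $3A_+(y)+A_+(Jy)=0$ for all $y$.
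Exchanging $y$ and $Jy$, we find $A_+=0$.

Hence $b_+$ is smooth, and $\nabla b_+$ is a parallel unit vector field with $\gamma$ as an integral curve.
Its flow gives an isometry $\R\times b_+^{-1}(0)\to X$.
The vector field $J\nabla b_+$ is also parallel.
By the de Rham decomposition theorem, these two fields are tangent to a flat K\"ahler factor $\C$
of the universal cover.\qedhere
\end{step}
\end{proof}

It remains to deduce the corollary. The argument is that of \cite{CG71}.

\begin{proof}[Proof of Corollary \ref{main-cor}]
A factor of a K\"ahler product inherits the bounds on the holomorphic sectional curvature.
Repeated application of Theorem \ref{main-thm} therefore decomposes the universal cover as
$\C^k\times F$, where $F$ is simply connected and contains no line.
If $H_g$ is positive at one point, then $k=0$.
Since a line in any covering space lifts to a line in the universal cover, the first assertion follows.

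Suppose that the isometry group of $X$ acts cocompactly.
Then the same is true for $\C^k\times F$.
Every line in this product is tangent to the factor $\C^k$, so isometries preserve the two factors.
If $F$ were non-compact, it would contain a ray $\sigma$.
Move the points $\sigma(i)$ into a fixed compact set by isometries.
A subsequence of the moved rays then converges to a line in $F$, which is a contradiction.
Thus $F$ is a simply connected compact K\"ahler manifold with semi-positive holomorphic sectional curvature.
By the theorem of Zhang--Zhang \cite{ZZ23} recalled in Section \ref{Sec-1},
it is projective and rationally connected.
\end{proof}

\begin{rem}\label{rem-compact}
Let $X$ be compact. Then $\pi_1(X)$ acts properly and cocompactly on the factor $\C^k$ by holomorphic isometries.
The stabilizer of a point of $\C^k$ is a finite group acting freely on $F$.
It is trivial, because $F$ has holomorphic Euler characteristic one.
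Hence $X\to\C^k/\pi_1(X)$ is a locally trivial fibration with rationally connected fiber $F$.
By Bieberbach's theorem, the base is a finite \'etale quotient of a complex torus.
This is the structure theorem proposed in \cite{Mat20} and first proved in \cite{Mat22}, \cite{Mat25}.
\end{rem}

\end{document}
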